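\documentclass{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ve}{\varepsilon}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}

\title{A Dirac-type theorem for the Oberwolfach problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Oberwolfach problem asks for a decomposition of a complete graph of odd order into copies of a given $2$-factor. Glock, Joos, Kim, K\"uhn and Osthus solved it for large orders, and conjectured that the complete graph can be replaced by any $n$-vertex regular graph of even degree at least $(\frac34+o(1))n$. We prove this conjecture. More generally, the cycle lengths may be prescribed separately for each $2$-factor of the decomposition. The constant $\frac34$ is best possible. Our argument shows that the threshold for this problem is the threshold for fractional triangle decompositions, which was recently determined by Delcourt and Postle.
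\end{abstract}

\section{Introduction}\label{sec:intro}

Many existence theorems of design theory are expected to survive when the complete graph is replaced by a graph of large minimum degree. The best known example is the conjecture of Nash-Williams, now a theorem of Delcourt and Postle~\cite{DP26}: a large $n$-vertex graph of minimum degree at least $\frac34n$ has a triangle decomposition whenever its degrees are even and its number of edges is divisible by $3$. Much less is known when the parts of the decomposition are spanning. In this paper we answer the following question asymptotically.

\begin{question}\label{ques:main}
How large must an even integer $r$ be so that every $r$-regular $n$-vertex graph can be decomposed into $2$-factors with any prescribed cycle lengths?
\end{question}

\subsection{The Oberwolfach problem}

In 1967, Ringel asked for which $2$-regular graphs $F$ on an odd number $n$ of vertices the edges of $K_n$ can be partitioned into copies of $F$. This is the Oberwolfach problem. When $F$ consists of triangles it is Kirkman's schoolgirl problem, solved by Ray-Chaudhuri and Wilson~\cite{RW} and independently by Lu. Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO} proved that a decomposition exists for every $F$ once $n$ is large, and their proof also covers regular host graphs that are very close to complete. Keevash and Staden~\cite{KS} solved the generalized problem, in which the factors need not be isomorphic, for all large dense typical graphs. Both proofs use Keevash's theorems on designs~\cite{K2}.

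Neither result applies to a general host of degree, say, $\frac45n$. Such a graph may have an independent set of size $\frac n5$, and then it has no dense typical spanning subgraph. The following common generalization of the Oberwolfach problem and of the asymptotic Nash-Williams conjecture for regular graphs was proposed in~\cite{GJKKO}; see also~\cite[Conjecture 3.9]{DP26}.

\begin{conjecture}[Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO}]\label{conj:main}
For every $\ve>0$ the following holds for all sufficiently large $n$. If $G$ is an $n$-vertex $r$-regular graph with $r\ge(\frac34+\ve)n$ even, and $F$ is an $n$-vertex $2$-regular graph, then $G$ can be decomposed into copies of $F$.
\end{conjecture}

When $F$ is a Hamilton cycle, $r\ge\lfloor n/2\rfloor$ suffices by a theorem of Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT}. A related Dirac-type theorem, on decomposing hypergraphs into perfect matchings, was recently obtained by Cheng, Glock and Lane~\cite{CGL}. For general $F$, the closest result to Conjecture~\ref{conj:main} is that one can cover all but $o(n^2)$ edges of $G$~\cite{CKKO,DP26}. To our knowledge, an exact decomposition was not known with any explicit constant below $1$ in place of $\frac34$, even when $F$ consists of triangles.

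\begin{theorem}\label{thm:simple}
Conjecture~\ref{conj:main} is true.
\end{theorem}

\subsection{Transversals}

We prove a stronger statement, in which each part of the decomposition has its own requirement.

\begin{definition}
Let $\calH=(\calH_1,\dots,\calH_m)$, where each $\calH_i$ is a family of graphs on subsets of $V(G)$. A decomposition of $G$ into $J_1,\dots,J_m$ is \emph{$\calH$-transversal} if $J_i\in\calH_i$ for all $i\in[m]$. If $\calH_i$ consists of all copies of a graph $F_i$, we speak of an \emph{$(F_1,\dots,F_m)$-decomposition}.
\end{definition}

Our starting point is the work of Lee~\cite{Lee} on transversal Steiner triple systems, where each $\calH_i$ is a family of triples of large minimum codegree. Lee regards the indices $i$ as colors and treats them as a second resource besides the edges. Some colors are reserved for covering the leftover of an approximate decomposition. The remaining edges and colors are then absorbed together by structures of degeneracy at most $4$, which can be embedded greedily above density $\frac34$. This reduces the exact colored problem to an uncolored fractional one. We carry out such a reduction when every color is a spanning subgraph.

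\subsection{Fractional relaxations}

A \emph{fractional triangle decomposition} of a graph gives nonnegative weights to its triangles so that each edge lies in triangles of total weight $1$. Let $\delta^*$ be the infimum of those $\delta$ for which every large $n$-vertex graph of minimum degree at least $\delta n$ has one. The graphs in Proposition~\ref{prop:lower} below show that $\delta^*\ge\frac34$. Delcourt and Postle proved $\delta^*\le\frac{7+\sqrt{21}}{14}<0.828$ in~\cite{DP21}, and determined $\delta^*$ in a recent preprint.

\begin{theorem}[Delcourt and Postle~\cite{DP26}]\label{thm:DP}
$\delta^*=\frac34$.
\end{theorem}

The number $\delta^*$ enters our proof only through the next theorem. It is the case of $2$-regular graphs in the bandwidth theorem for approximate decompositions~\cite{CKKO}. (That theorem is phrased in terms of the threshold for approximate triangle decompositions of regular graphs, which is at most $\delta^*$ by~\cite{HR}. This consequence is also recorded in~\cite{DP26}.)

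\begin{theorem}[Condon, Kim, K\"uhn and Osthus~\cite{CKKO}]\label{thm:CKKO}
For all $\ve,\nu>0$ the following holds for all sufficiently large $n$. Let $G$ be an $n$-vertex regular graph of degree at least $(\delta^*+\ve)n$, and let $F_1,\dots,F_m$ be $n$-vertex $2$-regular graphs with $mn\le(1-\nu)e(G)$. Then $G$ contains edge-disjoint copies of $F_1,\dots,F_m$.
\end{theorem}

\subsection{Our results}

Our main theorem removes the error term $\nu$.

\begin{theorem}\label{thm:main}
For every $\ve>0$ the following holds for all sufficiently large $n$. Let $G$ be an $n$-vertex $r$-regular graph with $r\ge(\delta^*+\ve)n$ even, and let $F_1,\dots,F_{r/2}$ be any $n$-vertex $2$-regular graphs. Then $G$ has an $(F_1,\dots,F_{r/2})$-decomposition.
\end{theorem}

The usual obstruction to triangle decompositions, which goes back to Graham (see~\cite{DP26}), gives a lower bound.

\begin{proposition}\label{prop:lower}
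If $12$ divides $n$, there is an $n$-vertex regular graph of even degree at least $\frac34n-2$ with no decomposition into triangle factors.
\end{proposition}

\begin{proof}
Let $d\in\{\frac n4-2,\frac n4-1\}$ be even. Take two disjoint $d$-regular graphs on $\frac n2$ vertices and add all $\frac{n^2}4$ edges between them. Every triangle has at least one edge inside a part and at most two edges between the parts. Since only $\frac{dn}2<\frac{n^2}8$ edges lie inside the parts, there is no triangle decomposition, not even a fractional one.
\end{proof}

Theorems~\ref{thm:DP} and~\ref{thm:main} give the following corollary, whose first part contains Theorem~\ref{thm:simple}.

\begin{corollary}\label{cor:main}
For every $\ve>0$ the following hold for all sufficiently large $n$.
\begin{enumerate}
\item[(1)] Every $n$-vertex regular graph of even degree at least $(\frac34+\ve)n$ can be decomposed into $2$-factors of any prescribed isomorphism types.
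\item[(2)] In particular, this holds for every $n$-vertex complete multipartite graph of even degree with at least five parts, all of the same size.
\item[(3)] If $n$ is odd, any set of at most $(\frac18-\ve)n$ edge-disjoint $2$-factors of $K_n$ extends to a $2$-factorization whose other factors have any prescribed isomorphism types.
\end{enumerate}
\end{corollary}

Using~\cite{DP21} instead of the preprint~\cite{DP26}, one obtains (1) for degree at least $0.828n$. Part (2) concerns the equipartite Oberwolfach problem, which Liu~\cite{Liu} solved when all cycles have the same length. Our proof does not use Keevash's theorems on designs, so it is also a new solution of the Oberwolfach problem for large $n$.

\paragraph{Proof sketch.}
As in~\cite{GJKKO}, we set aside a few of the factors and build a sparse regular graph $A^*\subseteq G$ such that $A^*\cup L$ decomposes into these factors for every regular graph $L$ of a certain small degree. Theorem~\ref{thm:CKKO} packs the other factors into $G\setminus A^*$ and leaves such an $L$. We call the reserved factors colors. By pigeonhole, either all of them have many cycles of one short length, or all of them have many vertices on long cycles.

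We first absorb the edges. In each color we leave a few short cycles or short paths unembedded, and call them slots. We show that $L$, together with a fixed graph, has a transversal decomposition with one part for each slot. Here we follow Lee's scheme: reserved slots push the leftover into a graph known in advance, and exclusive absorbers of degeneracy $4$ deal with what remains. Lee uses a vortex to reduce the possible leftovers to a short list. We use a lemma on circulations instead, which lets us cut every possible leftover into bounded blocks from a short list. The idea of fixing such a list comes from the refined absorption of Delcourt and Postle~\cite{DP24}. The idea of first finding a signed solution and then cancelling its terms comes from Keevash~\cite{K1}.

At this point every color has the right number of vertices, but we do not control which vertices its slots occupy. So the second resource to be absorbed is the set of pairs (color, vertex). Suppose that $k$ colors share $k$ edge-disjoint isomorphic graphs on vertex sets $I\cup\{u_1\},\dots,I\cup\{u_k\}$. By handing out these graphs in different ways, we can distribute $u_1,\dots,u_k$ among the colors as we like without changing the set of edges used. We connect many such devices into a network. Because $L$ is regular, the required corrections form a circulation, and the same lemma on circulations shows that a sparse network can make all of them.

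\paragraph{Organization.}
Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:circ} proves the lemma on circulations, and Section~\ref{sec:exclusive} constructs absorbers for cycle decompositions. The two main lemmas, one for the edges and one for the colors, are in Section~\ref{sec:transversal}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and state open problems in Section~\ref{sec:concluding}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}

We write $[n]=\{1,\dots,n\}$. Constants in a hierarchy $a\ll b\ll c$ are positive and are chosen from right to left, each sufficiently small in terms of the earlier ones. Constants hidden in $O(\cdot)$ depend at most on the cycle length $\ell$. A \emph{family} may have repeated members.

For graphs $G$ and $H$, the graph $G\setminus H$ is obtained from $G$ by deleting the edges of $H$. The length of a path or cycle is its number of edges. A graph is \emph{even} if all its degrees are even, and \emph{$C_\ell$-divisible} if in addition $\ell$ divides its number of edges.

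\subsection{Embeddings and templates}

We often choose vertices greedily and need to spread the choices evenly.

\begin{observation}\label{obs:busy}
Suppose that we make at most $\gamma n^2$ successive choices of a vertex. Call a vertex \emph{busy} once it has been chosen at least $\sqrt\gamma n$ times. Then there are never more than $\sqrt\gamma n$ busy vertices. If we never choose a busy vertex, then each vertex is chosen at most $\sqrt\gamma n+1$ times.
\end{observation}

The word busy always refers to the greedy procedure being described at that moment.

A \emph{gadget} for $G$ is a graph $J$ with an independent, possibly empty, set of \emph{roots}, which are vertices of $G$, such that the other vertices of $J$ can be ordered so that each has at most four neighbors among the roots and the earlier vertices. A copy of a gadget in $G$ must keep the roots in place.

\begin{lemma}\label{lem:greedy}
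Let $\frac1n\ll\gamma\ll\ve,\frac1K$, and let $G$ be an $n$-vertex graph with $\delta(G)\ge(\frac34+\ve)n$. Consider at most $\gamma n^2$ gadgets with at most $K$ vertices each, such that every vertex of $G$ is a root of at most $\gamma n$ of them. Then $G$ contains edge-disjoint copies of these gadgets such that each vertex lies in at most $2\sqrt{K\gamma}\,n$ copies.
\end{lemma}

\begin{proof}
Embed the gadgets one at a time, vertex by vertex, avoiding busy vertices. There are at most $K\gamma n^2$ choices. So each vertex lies in at most $2\sqrt{K\gamma}\,n$ copies and in at most $2K\sqrt{K\gamma}\,n$ used edges. Any four vertices have at least $4\ve n$ common neighbors in $G$. At most $(8K+1)\sqrt{K\gamma}\,n+K$ of these are busy, lie in the current copy, or are joined to one of the four by a used edge. Hence a choice is always available.
\end{proof}

For spanning subgraphs we use the swapping argument of Sauer and Spencer~\cite{SS}, with some images prescribed.

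\begin{lemma}\label{lem:swap}
Let $F$ and $H$ be $m$-vertex graphs such that $\Delta(F)\le2$ and each vertex of $H$ is nonadjacent to at most $d$ other vertices. Let $B$ be an independent set of $F$ with $m>4d+|B|+3$. Then every injection $B\to V(H)$ extends to an embedding of $F$ in $H$.
\end{lemma}

\begin{proof}
Extend it to a bijection $\phi$ that maps as few edges as possible to non-edges. Suppose that some edge is mapped to a non-edge, and let $x\notin B$ be an end of it. At most $2d$ vertices $z\notin N_F(x)$ have $\phi(z)$ nonadjacent to a vertex of $\phi(N_F(x))$. At most $2d$ vertices $z\notin N_F(x)$ have a vertex of $\phi(N_F(z))$ nonadjacent to $\phi(x)$. So some $z\notin B\cup\{x\}\cup N_F(x)$ is of neither kind. After swapping $\phi(x)$ and $\phi(z)$, all edges at $x$ and $z$ are mapped to edges, contrary to the choice of $\phi$.
\end{proof}

We also need Montgomery's robustly matchable graphs.

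\begin{lemma}[Montgomery~{\cite[Lemma 10.7]{M}}]\label{lem:montgomery}
There is $m_0$ such that for every $m\ge m_0$ there is a bipartite graph of maximum degree at most $100$ with parts $P$ and $Q\cup Z^*$, where $|P|=3m$ and $|Q|=|Z^*|=2m$, in which deleting any $m$ vertices of $Z^*$ leaves a graph with a perfect matching.
\end{lemma}

\begin{definition}
Let $Z$ be a finite set and $0\le k\le|Z|$. A \emph{$(Z,k)$-template} is a bipartite graph of maximum degree at most $100$ with parts $P$ and $Q\cup Z$, where $Q\cap Z=\emptyset$, such that deleting any $k$ vertices of $Z$ leaves a graph with a perfect matching, and no vertex of $P$ has two neighbors in $Z$.
\end{definition}

\begin{lemma}\label{lem:template}
For all $Z$ and $0\le k\le|Z|$ there is a $(Z,k)$-template with $O(|Z|)$ vertices.
\end{lemma}

\begin{proof}
We may assume $Z\neq\emptyset$. Apply Lemma~\ref{lem:montgomery} with $m=\max\{|Z|,m_0\}$ and regard $Z$ as a subset of $Z^*$. Delete $m-k$ vertices of $Z^*\setminus Z$ and move the rest of $Z^*\setminus Z$ to $Q$. Finally, replace each edge $pz$ with $z\in Z$ by a path $pq'p'z$ with new vertices $q'\in Q$ and $p'\in P$. To convert a perfect matching, use $pq'$ and $p'z$ if it contained $pz$, and use $q'p'$ otherwise.
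\end{proof}

All templates below are taken from Lemma~\ref{lem:template}.

\subsection{Probabilistic inequalities}

\begin{lemma}[Chernoff--Hoeffding bounds, see~\cite{JLR}]\label{lem:chernoff}
If $X$ is a sum of independent random variables with values in $[0,1]$ and $\mu\ge\mathbb EX$, then $\Pr(X\ge2\mu)\le e^{-\mu/3}$ and $\Pr(X\le\frac12\mathbb EX)\le e^{-\mathbb EX/8}$. If $X$ is hypergeometric with sample size $h$ and $\lambda>0$, then $\Pr(X\ge\mathbb EX+\lambda h)\le e^{-2\lambda^2h}$.
\end{lemma}

\section{Circulations}\label{sec:circ}

An \emph{arc} on a set $V$ is an ordered pair of distinct elements, and a \emph{directed triangle} consists of three arcs $(x,y),(y,z),(z,x)$. A family of arcs is \emph{balanced} if each vertex is the head of as many of its members as it is the tail of. It is \emph{symmetric} if it contains $(u,v)$ and $(v,u)$ equally often for all $u,v$. The goal of this section is the following lemma.

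\begin{lemma}\label{lem:circ}
Let $|V|=n$ be sufficiently large and $D\ge n^{3/4}$. Let $\calA$ be a family of arcs on $V$ such that each vertex lies in at most $D$ of them. Then there is a family $\calT$ of directed triangles on $V$, with each vertex in at most $10^4D$ of them, that has the following property. For every balanced $\calA'\subseteq\calA$ there is $\calT'\subseteq\calT$ such that $\calA'$ and the arcs of the members of $\calT'$ together form a symmetric family.
\end{lemma}

A \emph{flow} is a formal real combination of symbols $[x,y]$, subject to $[y,x]=-[x,y]$ and $[x,x]=0$. It is a \emph{circulation} if the net flow out of each vertex is zero. A closed walk $W=(x_1,\dots,x_k)$ gives the circulation $\partial W=[x_1,x_2]+\dots+[x_k,x_1]$. We write $\|\cdot\|$ for the largest absolute value of a coefficient.

Let $H_d$ be the graph on $[q]^d$ in which two vertices are adjacent if they differ in exactly one coordinate. A \emph{face} of $H_d$ is a triangle, or a $4$-cycle along which two coordinates vary. We fix a direction on each face and extend $\partial$ linearly to combinations of faces. Each edge lies in at most $dq$ faces, and each vertex in at most $d^2q^2$. The next proof begins with an averaging argument of the kind used for coboundary expansion (see~\cite{Gr}).

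\begin{lemma}\label{lem:fill}
For every integer circulation $f$ on $H_d$ there is an integer combination $g$ of faces with $\partial g=f$ and $\|g\|\le3\|f\|/q+5d^2q$.
\end{lemma}

\begin{proof}
For $d=0$ there is nothing to prove. For $a\in[q]$, let $\pi_a$ replace the last coordinate of a vertex by $a$. Its image, the $a$th \emph{layer}, is a copy of $H_{d-1}$. Let $f=\sum f_{xy}[x,y]$ be a real circulation, with one term for each edge. Then $\pi_af=\sum f_{xy}[\pi_ax,\pi_ay]$ is a circulation on the $a$th layer with $\|\pi_af\|\le q\|f\|$. Moreover,
\[
f-\pi_af=\sum f_{xy}\,\partial(x,y,\pi_ay,\pi_ax),
\]
because the terms $[v,\pi_av]$ on the right cancel. Each $\partial(x,y,\pi_ay,\pi_ax)$ is zero or is $\pm\partial\sigma$ for a face $\sigma$ not contained in a layer. A given face arises for at most three values of $a$, and for each of these from only one edge. Hence there are combinations $g_a$ of such faces, integral if $f$ is, with
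\begin{equation}\label{eq:project}
f=\pi_af+\partial g_a,\qquad\|g_a\|\le\|f\|,\qquad\Big\|\sum_{a\in[q]}g_a\Big\|\le3\|f\|.
\end{equation}
Averaging over $a$ gives $f=\sum_a\frac1q\pi_af+\partial(\frac1q\sum_ag_a)$, where $\|\frac1q\pi_af\|\le\|f\|$. The layers are disjoint, and the $g_a$ use no face inside a layer. So by induction on $d$, every real circulation $f$ equals $\partial g^*$ for a real combination $g^*$ with $\|g^*\|\le3\|f\|/q$.

Now let $f$ be integral, and round down the coefficients of $g^*$. Then $f'=f-\partial\lfloor g^*\rfloor=\partial(g^*-\lfloor g^*\rfloor)$ is an integer circulation with $\|f'\|\le dq$. By~\eqref{eq:project}, we have $f'=\pi_1f'+\partial g'$ with $g'$ integral, $\|g'\|\le dq$ and $\|\pi_1f'\|\le dq^2$. By induction on $d$, we have $\pi_1f'=\partial g''$ with $g''$ integral and $\|g''\|\le3dq+5(d-1)^2q$. Then $g=\lfloor g^*\rfloor+g'+g''$ is as required.
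\end{proof}

To move a circulation into $H_4$, we use the random routing of Valiant and Brebner~\cite{VB}.

\begin{proof}[Proof of Lemma~\ref{lem:circ}]
Let $q=\lfloor n^{1/4}\rfloor$ and identify $[q]^4$ with a subset of $V$. Fix a map $v\mapsto\bar v$ from $V$ to $[q]^4$ that takes each value at most twice. The \emph{route} from $x$ to $w$ in $H_4$ is the path that changes the coordinates of $x$ to those of $w$ from left to right. For each $a=(u,v)\in\calA$, choose $w\in[q]^4$ uniformly and independently. Let $W_a$ be the route from $\bar u$ to $w$, followed by the reverse of the route from $\bar v$ to $w$.

Fix a directed edge of $H_4$ that changes the $i$th coordinate. Only $q^{i-1}$ starting vertices allow a route to traverse it. Each of them starts at most $2D$ of our routes, and each such route traverses it with probability $q^{-i}$. So each edge is used at most $4D/q$ times in expectation, and each $W_a$ uses it at most twice. Since $D/q\ge n^{1/2}$, Lemma~\ref{lem:chernoff} lets us fix the walks so that every edge is used at most $8D/q$ times.

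For $a=(u,v)$, let $W_a^\circ$ be the closed walk that visits $v,u,\bar u$, follows $W_a$ to $\bar v$, and returns to $v$. It has length at most $11$. Each vertex lies on at most $3D+4q\cdot8D/q=35D$ of these closed walks. Let $\mathcal W$ consist of all $W_a^\circ$ and of $\lfloor104D/q^2\rfloor$ copies of every face in each of its two directions.

Let $\calA'\subseteq\calA$ be balanced. The walks $W_a$ with $a\in\calA'$ add up to an integer circulation $f$ on $H_4$ with $\|f\|\le8D/q$. Since the terms $[v,\bar v]$ cancel,
\[
\sum_{(u,v)\in\calA'}[u,v]+\sum_{a\in\calA'}\partial W_a^\circ=f.
\]
By Lemma~\ref{lem:fill} and $D\ge q^3$, we have $-f=\partial g$ for an integral $g$ with $\|g\|\le24D/q^2+80q\le104D/q^2$. Hence some $\mathcal W'\subseteq\mathcal W$ satisfies $\sum_{(u,v)\in\calA'}[u,v]+\sum_{W\in\mathcal W'}\partial W=0$.

Finally, $\partial(x_1,\dots,x_k)=\sum_{i=2}^{k-1}\partial(x_1,x_i,x_{i+1})$, and the terms with a repeated vertex vanish. Let $\calT$ consist of the remaining triangles, for all members of $\mathcal W$. Each vertex lies in at most $9\cdot35D+2\cdot16\cdot208D\le10^4D$ of them.
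\end{proof}

\section{Exclusive absorbers}\label{sec:exclusive}

We first absorb a single small graph. The construction is a version for $\ell$-cycles of the transformer in~\cite[Section 4.2]{Lee}, which in turn goes back to~\cite{BKLO,BGKLMO}.

\begin{lemma}\label{lem:exclusive}
Let $\ell\ge3$ and let $R$ be a nonempty $C_\ell$-divisible graph. There is a gadget $J$ with root set $V(R)$ such that both $J$ and $J\cup R$ can be decomposed into $\ell$-cycles.
\end{lemma}

\begin{proof}
Let $V(R)=\{u_1,\dots,u_k\}$. For each $j<k$, take a new vertex $b_j$, and extend each of the edges $u_jb_j$ and $b_ju_{j+1}$ to an $\ell$-cycle using new vertices. Let $B$ be the union of these cycles. Then $S=R\cup B$ is connected and $C_\ell$-divisible. Let $m=e(S)$, and let $S'$ consist of $m/\ell$ cycles of length $\ell$ on new vertices, disjoint except for one common vertex. Let $(v_1,\dots,v_m)$ and $(v'_1,\dots,v'_m)$ be Euler tours of $S$ and $S'$, with indices modulo $m$.

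Take a cycle on new vertices that passes through $x_1,y_1,z_1,w_1,\dots,x_m,y_m,z_m,w_m$ in this order, where the segments $x_i\cdots y_i$, $y_i\cdots z_i$ and $z_i\cdots w_i$ have length $\ell-2$ and the segments $w_i\cdots x_{i+1}$ have length $\ell-3$. (If $\ell=3$, then $w_i=x_{i+1}$.) Let $T$ be obtained from this cycle by joining each of $x_i,y_i,z_i,w_i$ to both $v_i$ and $v'_i$. The $\ell$-cycles
\[
v_iw_i\cdots x_{i+1}v_{i+1}v_i,\qquad v_iy_i\cdots z_iv_i,\qquad v'_ix_i\cdots y_iv'_i,\qquad v'_iz_i\cdots w_iv'_i\qquad(i\in[m])
\]
decompose $T\cup S$. By symmetry, $T\cup S'$ also decomposes into $\ell$-cycles. Put $J=B\cup T\cup S'$. Then $J=B\cup(T\cup S')$ and $J\cup R=(T\cup S)\cup S'$ have the required decompositions.

The set $V(R)$ is independent in $J$. Order the other vertices as follows: the $b_j$, the common vertex of the cycles of $S'$, the remaining vertices of $B\cup S'$, the $x_i$, and then all others. Each has at most four neighbors among the roots and the earlier vertices.
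\end{proof}

To absorb every divisible subgraph of a sparse graph, we cut it into bounded blocks.

\begin{observation}\label{obs:list}
Let $k\ge2$. Take a list of items and insert $k$ spare items after each of them. Call a set of $k$ entries \emph{close} if it lies within $k+1$ consecutive entries. Each entry lies in at most $k(k+1)$ close sets. If we delete some original items, and the number of remaining original items is divisible by $k$, then the remaining entries can be partitioned into close sets.
\end{observation}

Indeed, cut the remaining list into runs of $k$ entries. No run jumps over two deleted items, since at least $k$ spare items lie between them.

\begin{lemma}\label{lem:omni}
Let $\frac1n\ll\xi\ll\zeta,\ve,\frac1\ell$ with $\ell\ge3$. Let $G$ be an $n$-vertex graph with $\delta(G)\ge(\frac34+\ve)n$, and let $X\subseteq G$ be even with $\Delta(X)\le2\xi n$. Then there are a graph $A_1\subseteq G\setminus X$ and a set $\calD$ of $\ell$-cycles in $A_1\cup X$, with each vertex on at most $\zeta n$ of them, such that $A_1\cup R$ can be decomposed into members of $\calD$ for every $C_\ell$-divisible $R\subseteq X$.
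\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:circ} to the family of both orientations of all edges of $X$. We obtain $\calT$ with each vertex in $O(\xi n)$ of its members. For a pair $e$ of vertices, an \emph{$e$-path} is a path of length $\ell$ joining the two vertices of $e$. We take the following gadgets.
\begin{itemize}
\item An $e$-path $P_e$ for each edge $e$ of $X$, and an $e$-path $P_{T,e}$ for each $T\in\calT$ and each side $e$ of $T$.
\item Two spare $e$-paths for each $e$-path above.
\item For each edge of $X$, a set of $\ell$ spare cycles of length $\ell+1$, without roots.
\end{itemize}
By Lemma~\ref{lem:greedy} we can embed them edge-disjointly in $G\setminus X$, with each vertex on $O(\xi^{1/2}n)$ of them. Let $A_0$ be their union.

For each pair $e$, arrange the $e$-paths in a list as in Observation~\ref{obs:list} with $k=2$. Arrange the $(\ell+1)$-cycles $P_e+e$ and the spare cycles in one further such list, with $k=\ell$. A \emph{block} is the union of a close set in one of these lists, or the union of the three paths $P_{T,e}$ for some $T\in\calT$. Every block is $C_\ell$-divisible and has $O(1)$ vertices, and each vertex lies in $O(\xi^{1/2}n)$ blocks.

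We claim that $A_0\cup R$ decomposes into blocks for every $C_\ell$-divisible $R\subseteq X$. The even graph $X\setminus R$ has a balanced orientation. Let $\calT'\subseteq\calT$ be given by Lemma~\ref{lem:circ} for this orientation. For every $T\in\calT\setminus\calT'$, use the block of $T$. Since $\ell$ divides $e(R)$, the cycles $P_e+e$ with $e\in E(R)$ and all spare cycles can be grouped into blocks. What remains are the spare paths, the paths $P_e$ with $e\in E(X\setminus R)$, and the paths $P_{T,e}$ with $T\in\calT'$. By the choice of $\calT'$, for each pair $e$ an even number of non-spare $e$-paths remain. So Observation~\ref{obs:list} groups all remaining paths into blocks, which proves the claim.

For each block take the gadget of Lemma~\ref{lem:exclusive}. By Lemma~\ref{lem:greedy} we can embed these edge-disjointly in $G\setminus(X\cup A_0)$, with each vertex in $O(\xi^{1/4}n)$ of them. Let $A_1$ be the union of $A_0$ and these gadgets, and let $\calD$ be the set of all cycles in the two decompositions that come with each gadget. Given $R$, decompose $A_0\cup R$ into blocks. Decompose each of these blocks together with its gadget, and every other gadget by itself.
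\end{proof}

\section{Transversal absorbers and color-absorbers}\label{sec:transversal}

\subsection{Transversal absorbers}

We treat two cases at the same time.

\begin{definition}
In the \emph{cycle case}, $\ell\ge3$ is arbitrary, a \emph{slot} is just an index, and a \emph{filling} of a slot is any $\ell$-cycle. In the \emph{path case}, $\ell=400$, each slot comes with two distinct vertices called its \emph{poles}, and a filling is any path of length $200$ joining them. The \emph{interior} of a filling is the set of its vertices other than the poles of its slot.
\end{definition}

In the cycle case there are no poles, and all statements about them are void. The next lemma provides a decomposition that is transversal to a fixed collection of slots, whatever the leftover is.

\begin{lemma}\label{lem:transversal}
Fix one of the two cases, and let $\frac1n\ll\nu\ll p\ll\alpha,\ve,\frac1\ell$. Let $G$ be a graph on an $n$-set $V$ with $\delta(G)\ge(\frac34+\ve)n$. Let $\Gamma_1$ be a set of colors of even size with $\alpha n\le|\Gamma_1|\le n$, and let $t\le\nu n$ be a positive multiple of $\ell$. Then there are a graph $A\subseteq G$, a collection of slots, each with a color in $\Gamma_1$, and sets $Z_c\subseteq V$ for $c\in\Gamma_1$ that satisfy the following.
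\begin{enumerate}
\item[$(T1)$] $\Delta(A)\le pn$. Each color $c$ has at most $pn$ slots and $|Z_c|\le pn$. Each vertex lies in at most $pn$ of the sets $Z_c$.
\item[$(T2)$] No two slots of color $c$ share a pole, and the set $B_c$ of their poles is disjoint from $Z_c$.
\item[$(T3)$] For every $2t$-regular graph $L$ on $V$ that is edge-disjoint from $A$, the graph $A\cup L$ can be decomposed into fillings, one for each slot, so that for each $c$ the interiors of the fillings of color $c$ are pairwise disjoint subsets of $Z_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose constants with $\nu\ll\sigma\ll\xi\ll\zeta\ll\rho\ll p$. A \emph{socket} is a single slot in the cycle case, and a pair of slots with the same poles in the path case. An $\ell$-cycle \emph{fits} a socket if the poles are antipodal vertices of the cycle. Such a cycle splits into fillings of the slots of the socket. In general, edge-disjoint fillings of the slots of a socket form an even graph with $\ell$ edges.

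\medskip
\textbf{$\bullet$ Reserving edges, vertices and slots.}
Let $X$ contain each edge of $G$ with probability $\xi$, and for $c\in\Gamma_1$ let $Y_c$ contain each vertex with probability $\rho$, all independently. Any two vertices have at least $\frac n2$ common neighbors in $G$. By Lemma~\ref{lem:chernoff} we may assume that $\Delta(X)\le2\xi n$ and that the following hold.
\begin{enumerate}
\item[$(a)$] $|Y_c|\le2\rho n$ for all $c$, and each vertex lies in at most $2\rho|\Gamma_1|$ of the sets $Y_c$.
\item[$(b)$] Each pair of vertices lies in at least $\frac12\rho^2|\Gamma_1|$ of the sets $Y_c$.
\item[$(c)$] For all $c$, any two vertices have at least $\frac14\rho\xi^2n$ common $X$-neighbors in $Y_c$.
\end{enumerate}
By Dirac's theorem, $G\setminus X$ has a Hamilton path. Adding a suitable subgraph of this path to $X$ makes $X$ even. Adding one more cycle of $G\setminus X$, of length between $3$ and $\ell+2$, makes $X$ $C_\ell$-divisible. Now $\Delta(X)\le4\xi n$. Apply Lemma~\ref{lem:omni}, with $2\xi$ in place of $\xi$, to obtain $A_1$ and $\calD$. Taking $R$ empty shows that $\ell$ divides $e(A_1)$ and $\Delta(A_1)\le2\zeta n$.

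Give each color $s=\lceil\sigma n\rceil$ slots, called \emph{cover slots}. In the path case we choose their poles as follows. Split $\Gamma_1$ into pairs. For each pair $\{c,c'\}$ choose $s$ disjoint pairs of vertices outside $Y_c\cup Y_{c'}$, avoiding busy vertices, and use each of them as the poles of one slot of color $c$ and one of color $c'$. Each vertex is then a pole of $O(\sigma^{1/2}n)$ cover slots. In both cases the cover slots are grouped into $m$ sockets, where $\frac12s|\Gamma_1|\le m\le s|\Gamma_1|$. Thus $tn\le\ell m\le e(X)$. Define the integer
\[
k=\frac{e(A_1)+e(X)+tn}{\ell}-m.
\]
Since $A_1\cup X$ decomposes into members of $\calD$, we have $0\le k\le|\calD|$.

\medskip
\textbf{$\bullet$ Sockets for the absorber.}
Take a $(\calD,k)$-template with parts $P$ and $Q\cup\calD$. It has $O(\zeta n^2)$ vertices. Create a new socket for each element of $Q\cup\calD$. In the path case, the poles of the socket of $C\in\calD$ are two antipodal vertices of $C$. We then choose the poles for the elements of $Q$ one at a time, avoiding busy vertices and the poles of the at most $10^4$ sockets at distance two in the template. Each vertex is now a pole of $O(\zeta^{1/2}n)$ new sockets. No vertex of $P$ has two neighbors in $\calD$, so its neighbors have pairwise disjoint pairs of poles.

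For each $x\in P$ we want an $\ell$-cycle $C^x$ that fits the sockets of all neighbors of $x$. This is a gadget. Indeed, in the path case we put the $j$th of the at most $100$ pairs of poles at positions $2j$ and $2j+200$ of the cycle, so that the roots are independent. By Lemma~\ref{lem:greedy} we can find these cycles edge-disjointly in $G\setminus(X\cup A_1)$, with each vertex on $O(\zeta^{1/4}n)$ of them. Put
\[
A=X\cup A_1\cup\bigcup_{x\in P}C^x.
\]

The \emph{candidates} for a new socket are the cycles $C^x$ of its neighbors, together with $C$ itself if it is the socket of $C\in\calD$. Every new socket has between $1$ and $101$ candidates. The \emph{range} of a slot in a new socket is the set of all vertices on these candidates, so it contains the poles. Each vertex lies in $O(\zeta^{1/4}n)$ ranges.

Color the new slots one at a time. We require that each color $c$ is given to at most $\rho n$ of them, and that their ranges are disjoint from each other, from $Y_c$, and from the poles of the cover slots of color $c$. By $(a)$, the number of colors excluded at any step is
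\[
O(\zeta n/\rho)+101\ell\big(O(\zeta^{1/4}n)+2\rho|\Gamma_1|+O(\sigma^{1/2}n)\big)<|\Gamma_1|,
\]
so this is possible. Let $Z_c$ be the union of $Y_c$ and the ranges of color $c$, with the poles of color $c$ removed. Then $Y_c\subseteq Z_c$, and $(T1)$ and $(T2)$ hold.

\medskip
\textbf{$\bullet$ Covering down.}
Let $L$ be as in $(T3)$. We assign the edges of $L$ to distinct cover slots so that the edges assigned to slots of color $c$ form a matching inside $Y_c$. This can be done greedily by $(b)$. Indeed, for each edge at most $4t$ colors are excluded by adjacent edges, at most $tn/s$ colors have no free cover slot, and $4t+tn/s<\frac12\rho^2|\Gamma_1|$.

Next we fill all cover slots, one at a time. If an edge of $L$ is assigned to the slot, it is included in the filling. In the path case it is placed as the $100$th edge. All other edges of the filling will be unused edges of $X$. For a slot of color $c$, we choose the missing vertices one by one in $Y_c$. We avoid busy vertices, the ends of the edges assigned to color $c$, and the vertices chosen earlier for color $c$. Throughout, each vertex lies on $O(\sigma^{1/2}n)$ fillings. A missing vertex has at most two neighbors that are already placed. So only $O(\sigma^{1/2}n)$ of the vertices provided by $(c)$ are excluded, and the procedure succeeds.

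\medskip
\textbf{$\bullet$ Filling the remaining slots.}
The fillings of the cover slots form an even graph with $\ell m$ edges that contains $L$. Hence the graph $R$ of unused edges of $X$ is even and has $e(X)+tn-\ell m$ edges, so it is $C_\ell$-divisible. By Lemma~\ref{lem:omni}, some $\calD'\subseteq\calD$ decomposes $A_1\cup R$. Counting edges gives $|\calD'|=k$. Put each $C\in\calD'$ into its own socket. The template has a perfect matching after deleting $\calD'$, and this assigns the cycles $C^x$ bijectively to the other new sockets. Each new socket receives one of its candidates, so the way we colored the slots gives $(T3)$.
\end{proof}

\subsection{Color-absorbers}

In $(T3)$, the set of vertices occupied by a color depends on $L$. We now build the network that compensates for this. No host graph is involved yet.

\begin{definition}
A \emph{cell} $g$ consists of a nonempty set $\Gamma_g$ of at most $101$ colors and a multiset $U_g$ of $|\Gamma_g|$ vertices. A \emph{state} of $g$ is a bijection $\pi_g$ from $\Gamma_g$ to the elements of $U_g$, counted with multiplicity. We say that $g$ \emph{gives} the vertex $\pi_g(c)$ to the color $c$.
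\end{definition}

\begin{lemma}\label{lem:color}
Let $\frac1n\ll p\ll\eta,\alpha$, let $|V|=n$, and let $\Gamma_1,\Gamma_2$ be disjoint sets of colors with $|\Gamma_1|\le n$ and $|\Gamma_2|\ge\alpha n$. For $c\in\Gamma_1$ let $W_c\subseteq Z_c\subseteq V$ and $B_c\subseteq V\setminus Z_c$, where $|Z_c|\le pn$ and $|B_c|\le2pn$. Suppose that each vertex lies in at most $pn$ of the sets $Z_c$. For $c\in\Gamma_2$ put $W_c=Z_c=B_c=\emptyset$. Then there are sets $S_c\subseteq V\setminus B_c$ for $c\in\Gamma_1\cup\Gamma_2$ and a family of at most $\eta n^2$ cells that satisfy the following.
\begin{enumerate}
\item[$(C1)$] $|S_c|\le\eta n$ for all $c$. Each color lies in at most $\eta n$ of the sets $\Gamma_g$, and each vertex lies in at most $\eta n$ of the multisets $U_g$.
\item[$(C2)$] Suppose that $W'_c\subseteq Z_c$ and $|W'_c|=|W_c|$ for all $c$, and that each vertex lies in as many sets $W'_c$ as sets $W_c$. Then the cells have states in which every color $c$ is given each vertex of $S_c\setminus W'_c$ exactly once, and no other vertex. Moreover, $W'_c\subseteq S_c$.
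\end{enumerate}
\end{lemma}

\begin{proof}
For each $c\in\Gamma_1$ take a $(Z_c,|W_c|)$-template with parts $P_c$ and $Q_c\cup Z_c$, where the sets $P_c$ are disjoint. Identify $Q_c$ with a subset of $V\setminus(Z_c\cup B_c)$, choosing its vertices one by one and avoiding busy vertices. Put $S_c=Q_c\cup Z_c$. Each vertex lies in $O(p^{1/2}n)$ of these sets. Fix a perfect matching $\mu_c\colon P_c\to S_c\setminus W_c$ of the template with $W_c$ deleted.

Let $\calA$ contain an arc $(\mu_c(x),u)$ for each $c\in\Gamma_1$, each $x\in P_c$ and each neighbor $u\ne\mu_c(x)$ of $x$. Each vertex lies in $O(p^{1/2}n)$ of these arcs. Let $\calT$ be given by Lemma~\ref{lem:circ}, so that each vertex lies in $O(p^{1/2}n)$ members of $\calT$.

The cells will be connected by \emph{wires}. A wire has two distinct \emph{ends} in $V$, belongs to exactly two cells, and will receive a color from $\Gamma_2$. The set $\Gamma_g$ consists of the colors of the wires of $g$, with one addition in $(i)$ below. Create an \emph{outer wire} for each arc of $\calA$ and for each arc of each member of $\calT$, with the same ends as the arc. There are three kinds of cells.
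\begin{enumerate}
\item[$(i)$] Each $x\in P_c$ is a cell. It contains the color $c$ and the wires of the arcs $(\mu_c(x),u)$ that were defined from $x$. Its multiset is the set of neighbors of $x$ in the template.
\item[$(ii)$] Each $T\in\calT$ is a cell. It contains the wires of the three arcs of $T$, and its multiset is $V(T)$.
\item[$(iii)$] For each pair $\{u,v\}$ of vertices, taken in a fixed order $u,v$, let $Z_{uv}$ be the set of outer wires with these ends, and let $k_{uv}$ of them be directed from $v$ to $u$. Take a $(Z_{uv},k_{uv})$-template with parts $P_{uv}$ and $Q_{uv}\cup Z_{uv}$. Each edge of this template is an \emph{inner wire} with ends $u,v$. Each vertex of the template is a cell containing the incident inner wires, and the cell of $z\in Z_{uv}$ also contains the outer wire $z$. The multiset of a cell in $P_{uv}$ has one copy of $u$, and all its other elements are $v$. The multiset of a cell in $Q_{uv}\cup Z_{uv}$ has one copy of $v$, and all its other elements are $u$.
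\end{enumerate}
Each vertex is an end of $O(p^{1/2}n)$ wires and lies in $O(p^{1/2}n)$ of the multisets. In particular, there are $O(p^{1/2}n^2)$ wires and cells. Color the wires greedily from $\Gamma_2$ so that wires with a common end get different colors and each color is used at most $\eta n/2$ times. Only $O(p^{1/2}n/\eta)$ colors are excluded at each step. Any two wires in a cell have a common end, so the colors in a cell are distinct. For $c\in\Gamma_2$ let $S_c$ be the set of ends of the wires of color $c$. Then $(C1)$ holds.

Let $(W'_c)$ be as in $(C2)$. For $c\in\Gamma_1$ take a perfect matching $\mu'_c\colon P_c\to S_c\setminus W'_c$ of the template with $W'_c$ deleted. It suffices to find states in which each $x\in P_c$ gives $\mu'_c(x)$ to $c$, and each wire is given one of its ends by one of its cells and the other end by the other cell.

Let $\calA'\subseteq\calA$ consist of the arcs $(\mu_c(x),\mu'_c(x))$ for all $c$ and all $x\in P_c$ with $\mu'_c(x)\ne\mu_c(x)$. The indegree minus the outdegree of a vertex $v$ in $\calA'$ equals
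\[
|\{c\in\Gamma_1:v\in S_c\setminus W'_c\}|-|\{c\in\Gamma_1:v\in S_c\setminus W_c\}|=0.
\]
So $\calA'$ is balanced, and Lemma~\ref{lem:circ} provides $\calT'\subseteq\calT$. Call an outer wire \emph{active} if it comes from $\calA'$ or from a member of $\calT'$. Let each cell of kind $(i)$ or $(ii)$ give every active wire its tail and every inactive wire its head, and let $x\in P_c$ give $\mu'_c(x)$ to $c$. These are states. Indeed, a cell of kind $(ii)$ gives out either its three tails or its three heads. A cell $x\in P_c$ with no active wire gives $\mu_c(x)$ to $c$ and its other neighbors to its wires, and otherwise $c$ and the unique active wire trade their vertices.

Now fix a pair $u,v$ as in $(iii)$. Let $Z'\subseteq Z_{uv}$ be the set of outer wires that still need $v$. These are the inactive wires directed from $v$ to $u$ and the active wires directed from $u$ to $v$. The active wires form a symmetric family, so $|Z'|=k_{uv}$. Hence the template has a perfect matching $M$ after deleting $Z'$. Each wire in $M$ is given $u$ by its cell in $P_{uv}$ and $v$ by its other cell. Each other inner wire is given $v$ by its cell in $P_{uv}$ and $u$ by its other cell. The cell of $z\in Z_{uv}$ gives the outer wire $z$ the vertex $v$ if $z\in Z'$, and $u$ otherwise. Then each cell in $P_{uv}$ gives out $u$ exactly once, and each cell in $Q_{uv}\cup Z_{uv}$ gives out $v$ exactly once. So these are states, and every wire has been given both of its ends.
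\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $b\ge400$ and further constants with
\[
\tfrac1n\ll\nu\ll p\ll\eta\ll\alpha\ll\tfrac1b\ll\ve.
\]
Let $V=V(G)$. Since $\delta^*\ge\frac34$, we have $r\ge(\frac34+\ve)n$.

\medskip
\textbf{$\bullet$ Choosing the colors.}
Say that $F_i$ has \emph{long type} if at least $\frac n2$ of its vertices lie on cycles of length at least $b+2$. It then has an induced subgraph consisting of at least $\frac n{4(b+2)}$ disjoint paths of length $b$. Otherwise, for some $3\le\ell\le b+1$ it has at least $\frac n{2b(b+1)}$ cycles of length $\ell$, and we call one such $\ell$ its \emph{type}. There are $b$ types. So we can choose disjoint sets $\Gamma_1,\Gamma_2\subseteq[r/2]$, each of size $2\lceil\alpha n\rceil$, such that all $F_c$ with $c\in\Gamma:=\Gamma_1\cup\Gamma_2$ have the same type.

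If this type is $\ell$, we work in the cycle case and let $J$ be the disjoint union of $b$ cycles of length $\ell$. If it is long, we work in the path case and let $J$ be a path of length $b$. Put $h=|V(J)|-1$, so that $b\le h\le b(b+1)$. Let $t$ be the largest multiple of $\ell$ with $t\le\nu n$.

\medskip
\textbf{$\bullet$ Placing a transversal absorber.}
Apply Lemma~\ref{lem:transversal} to obtain $A$, the slots, and the sets $Z_c$ and $B_c$. For each $2t$-regular graph $L$ on $V$ that is edge-disjoint from $A$, fix a decomposition as in $(T3)$. Let $W_c(L)\subseteq Z_c$ be the union of the interiors of its fillings of color $c$, which is empty for $c\in\Gamma_2$. The size of $W_c(L)$ does not depend on $L$. Also, every vertex $v$ satisfies
\begin{equation}\label{eq:degree}
d_A(v)+2t=2\,|\{c:v\in W_c(L)\}|+|\{c:v\in B_c\}|,
\end{equation}
so the number of sets $W_c(L)$ containing $v$ does not depend on $L$ either.

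By Dirac's theorem, $G\setminus A$ contains $t$ edge-disjoint Hamilton cycles. Let $L_0$ be their union. Apply Lemma~\ref{lem:color} with $W_c=W_c(L_0)$ to obtain the sets $S_c$ and the cells. From now on, an edge of $G$ is \emph{unused} if it is not in $A\cup L_0$ and has not yet been chosen below.

\medskip
\textbf{$\bullet$ Placing a color-absorber.}
For each cell $g$ in turn, we choose an $h$-set $I_g$ disjoint from $U_g$. For each element $u$ of $U_g$, counted with multiplicity, we also choose a copy of $J$ with vertex set $I_g\cup\{u\}$, called a \emph{piece}. We require the following.
\begin{enumerate}
\item[$(1)$] All pieces are edge-disjoint subgraphs of $G\setminus(A\cup L_0)$.
\item[$(2)$] For each $c\in\Gamma$, the sets $S_c$, $B_c$ and $I_g$ with $c\in\Gamma_g$ are pairwise disjoint.
\item[$(3)$] In the path case, all pieces of $g$ have the same two ends $x_g,y_g\in I_g$.
\end{enumerate}
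We avoid busy vertices when choosing the sets $I_g$. There are at most $h\eta n^2$ choices, so by $(C1)$ each vertex lies in pieces of at most $2\sqrt{h\eta}\,n$ cells.

When we reach $g$, call a vertex \emph{allowed} if it is not busy, not in $U_g$, and not excluded by $(2)$. By $(T1)$ and $(C1)$, every vertex is joined by unused edges to at least $(\frac34+\frac34\ve)n$ allowed vertices. Sample $h$ allowed vertices uniformly without replacement to form $I_g$. Consider a vertex of $U_g$, or condition on the $i$th sampled vertex. By Lemma~\ref{lem:chernoff}, the probability that more than $(\frac14-\frac\ve2)h$ other vertices of $I_g$ are not joined to it by an unused edge is at most $e^{-\ve^2(h-1)/8}$. Since $(h+101)e^{-\ve^2(h-1)/8}<1$, we can fix $I_g$ so that this happens for no vertex of $I_g\cup U_g$. In the path case pick any distinct $x_g,y_g\in I_g$.

We find the at most $101$ pieces of $g$ one after another, by applying Lemma~\ref{lem:swap} to the graph of unused edges on $I_g\cup\{u\}$. We may take $d=(\frac14-\frac\ve2)h+201$ and $|B|\le2$, and indeed $h+1>4d+5$.

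\medskip
\textbf{$\bullet$ Embedding the rest of each color.}
For $c\in\Gamma$, let $V_c$ be the union of the sets in $(2)$. Then $|V_c|\le\ve n/10$. Fix an induced subgraph $F_c^0$ of $F_c$ that is the disjoint union of a copy of a filling for each slot of color $c$ and a copy of $J$ for each cell $g$ with $c\in\Gamma_g$. This is possible by the type of $F_c$, as there are at most $pn$ such slots and at most $\eta n$ such cells. By $(C2)$ with $W'_c=W_c$, the number of these cells is $|S_c|-|W_c|$. Hence $|V(F_c^0)|=|V_c|$.

In the cycle case let $F_c^1=F_c-V(F_c^0)$. In the path case let $F_c^1$ be obtained from $F_c$ by deleting the internal vertices of the paths of $F_c^0$. The ends of these paths form an independent set in $F_c^1$. We prescribe their images to be the poles of the corresponding slots and the vertices $x_g,y_g$ of the corresponding cells. These images are distinct by $(T2)$ and $(2)$. Let $E_c$ be the set of them, with $E_c=\emptyset$ in the cycle case.

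For each $c\in\Gamma$ in turn, we embed $F_c^1$ with these prescribed images as a spanning subgraph of the graph of unused edges on $(V\setminus V_c)\cup E_c$. At all times each vertex lies in at least $(\frac34+\frac\ve2)n$ unused edges. So Lemma~\ref{lem:swap} applies with $d=(\frac14-\frac\ve2)n$. Let $A^*$ be the union of $A$, all pieces, and the copies of the graphs $F_c^1$.

\medskip
\textbf{$\bullet$ The absorbing property.}
We claim the following.
\begin{equation}\label{eq:absorb}
\parbox{0.85\linewidth}{For every $2t$-regular graph $L$ on $V$ that is edge-disjoint from $A^*$, the graph $A^*\cup L$ has an $(F_c)_{c\in\Gamma}$-decomposition.}\tag{$\ast$}
\end{equation}
Decompose $A\cup L$ into fillings as fixed above. By~\eqref{eq:degree}, the sets $W'_c=W_c(L)$ satisfy the assumptions of $(C2)$. Let $\pi_g$ be the resulting states. Give each color $c$ its fillings and, for each cell $g$ with $c\in\Gamma_g$, the piece of the element $\pi_g(c)$. Each piece is given to exactly one color. By $(T2)$, $(T3)$, $(C2)$ and $(2)$, the fillings and pieces of color $c$ are vertex-disjoint and cover exactly $V_c$. They form a copy of $F_c^0$ in which every path has its prescribed ends. Together with the copy of $F_c^1$, they therefore form a copy of $F_c$. This proves~\eqref{eq:absorb}.

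\medskip
\textbf{$\bullet$ Packing the remaining factors.}
Applying~\eqref{eq:absorb} to $L_0$ shows that $A^*$ is $(2|\Gamma|-2t)$-regular. So $G'=G\setminus A^*$ is regular of degree $r-2|\Gamma|+2t\ge(\delta^*+\frac\ve2)n$. The graphs $F_i$ with $i\notin\Gamma$ have $e(G')-tn\le(1-\nu)e(G')$ edges in total, because $t\ge\nu n/2$. By Theorem~\ref{thm:CKKO}, they have edge-disjoint copies in $G'$. The remaining edges of $G'$ form a $2t$-regular graph $L$, and~\eqref{eq:absorb} completes the decomposition of $G$.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We showed that the answer to Question~\ref{ques:main} is at most $(\frac34+o(1))n$, and Proposition~\ref{prop:lower} shows that the constant cannot be lowered. Our proof needs the slack $\ve n$, both in Theorem~\ref{thm:CKKO} and in the greedy embeddings. As no slack is needed for triangle decompositions~\cite{DP26}, it is natural to ask for more.

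\begin{question}
Is there a constant $C$ such that Corollary~\ref{cor:main}(1) holds for all even degrees at least $\frac34n+C$?
\end{question}

The lower bound uses triangles, and for Hamilton cycles the threshold is $\frac12$~\cite{CKLOT}. We expect that short cycles are the only reason for a threshold above $\frac12$.

\begin{conjecture}
For every $\ve>0$ there is $g$ such that the following holds for all sufficiently large $n$. If $G$ is an $n$-vertex $r$-regular graph with $r\ge(\frac12+\ve)n$ even, and $F_1,\dots,F_{r/2}$ are $n$-vertex $2$-regular graphs of girth at least $g$, then $G$ has an $(F_1,\dots,F_{r/2})$-decomposition.
\end{conjecture}

Lemmas~\ref{lem:circ} and~\ref{lem:color} involve neither a host graph nor the structure of the factors. They may therefore be useful for this conjecture and for other resolvable designs.

\begin{thebibliography}{99}

\bibitem{BGKLMO} B.~Barber, S.~Glock, D.~K\"uhn, A.~Lo, R.~Montgomery and D.~Osthus, Minimalist designs, \emph{Random Structures Algorithms} 57 (2020), 47--63.

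\bibitem{BKLO} B.~Barber, D.~K\"uhn, A.~Lo and D.~Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.

\bibitem{CGL} Y.~Cheng, S.~Glock and A.~Lane, On the factorization of Dirac hypergraphs, arXiv:2611.27781 (2026).

\bibitem{CKKO} P.~Condon, J.~Kim, D.~K\"uhn and D.~Osthus, A bandwidth theorem for approximate decompositions, \emph{Proc. Lond. Math. Soc.} 118 (2019), 1393--1449.

\bibitem{CKLOT} B.~Csaba, D.~K\"uhn, A.~Lo, D.~Osthus and A.~Treglown, Proof of the $1$-factorization and Hamilton decomposition conjectures, \emph{Mem. Amer. Math. Soc.} 244 (2016).

\bibitem{DP21} M.~Delcourt and L.~Postle, Progress towards Nash-Williams' conjecture on triangle decompositions, \emph{J. Combin. Theory Ser. B} 146 (2021), 382--416.

\bibitem{DP24} M.~Delcourt and L.~Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855 (2024).

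\bibitem{DP26} M.~Delcourt and L.~Postle, A proof of Nash-Williams' conjecture, arXiv:2606.11178 (2026).

\bibitem{GJKKO} S.~Glock, F.~Joos, J.~Kim, D.~K\"uhn and D.~Osthus, Resolution of the Oberwolfach problem, \emph{J. Eur. Math. Soc.} 23 (2021), 2511--2547.

\bibitem{Gr} M.~Gromov, Singularities, expanders and topology of maps. Part 2, \emph{Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem{HR} P.~E.~Haxell and V.~R\"odl, Integer and fractional packings in dense graphs, \emph{Combinatorica} 21 (2001), 13--38.

\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{K1} P.~Keevash, The existence of designs, arXiv:1401.3665 (2014).

\bibitem{K2} P.~Keevash, The existence of designs II, arXiv:1802.05900 (2018).

\bibitem{KS} P.~Keevash and K.~Staden, The generalised Oberwolfach problem, \emph{J. Combin. Theory Ser. B} 152 (2022), 281--318.

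\bibitem{Lee} H.~Lee, Towards a high-dimensional Dirac's theorem, arXiv:2310.15909 (2023).

\bibitem{Liu} J.~Liu, The equipartite Oberwolfach problem with uniform tables, \emph{J. Combin. Theory Ser. A} 101 (2003), 20--34.

\bibitem{M} R.~Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019), 106793.

\bibitem{RW} D.~K.~Ray-Chaudhuri and R.~M.~Wilson, Solution of Kirkman's schoolgirl problem, \emph{Proc. Sympos. Pure Math.} 19 (1971), 187--203.

\bibitem{SS} N.~Sauer and J.~Spencer, Edge disjoint placement of graphs, \emph{J. Combin. Theory Ser. B} 25 (1978), 295--302.

\bibitem{VB} L.~G.~Valiant and G.~J.~Brebner, Universal schemes for parallel communication, \emph{Proc. 13th ACM Symposium on Theory of Computing} (1981), 263--277.

\end{thebibliography}

\end{document}
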